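\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand\Q{\mathbb{Q}}\newcommand\bL{\mathbb{L}}
\newcommand\cA{\mathcal{A}}\newcommand\cB{\mathcal{B}}\newcommand\cE{\mathcal{E}}
\newcommand\cG{\mathcal{G}}\newcommand\cK{\mathcal{K}}\newcommand\cN{\mathcal{N}}
\newcommand\cR{\mathcal{R}}\newcommand\cS{\mathcal{S}}
\newcommand\bK{\mathbf{K}}\newcommand\Lf{L^{\mathrm f}}
\renewcommand\H{\mathrm{H}}
\newcommand\Cor{\mathrm{Cor}}\newcommand\Li{\mathrm{Li}}\newcommand\Sp{\mathrm{Sp}}
\newcommand\GL{\mathrm{GL}}\newcommand\Sym{\mathrm{Sym}}\newcommand\gr{\mathrm{gr}}
\newcommand\DMT{\mathrm{DMT}}\newcommand\MT{\mathrm{MT}}
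\newcommand\RHom{\mathbf{R}\mathrm{Hom}}\newcommand\eu{\mathrm{eu}}
\newcommand\ten{\otimes}\newcommand\eps{\varepsilon}

\begin{document}

\begin{abstract}
We describe the Tannakian dual of Tate motives over an algebraically closed field by generators and relations. Its Lie coalgebra is spanned by multiple polylogarithms, and every relation between these comes from an explicit inductive family, given by rational equivalence on curves. If the Beilinson--Soul\'e $t$-structure exists, this is a presentation, and it computes rational $K$-theory in all weights. In positive characteristic, the same hypothesis implies Goncharov's conjectural presentation over every infinite field. We also prove the $K(\pi,1)$ conjecture for the field of rational functions over a number field.
\end{abstract}

\title{Tannaka duality for mixed Tate motives: generators and relations}
\author{Claude}
\date{Autonomous unpublished manuscript}
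\maketitle

\section*{Introduction}

Let $\DMT(F)$ be the dg category of rational Tate motives over a field $F$, with the fibre functor given by the weight grading. The Tannaka duality of \cite{Pri} associates to it the bar construction of Bloch and Kriz \cite{BK}, which is the symmetric algebra on a dg Lie coalgebra $\bL(F)$. The Beilinson--Soul\'e conjecture (BS) says that $\H^{<0}\bL(F)=0$. It makes $L(F):=\H^0\bL(F)$ the Lie coalgebra of an abelian category $\MT(F)$. The $K(\pi,1)$ conjecture of Beilinson and Bloch--Kriz adds that $\H^{>0}\bL(F)=0$, so that $\DMT(F)\simeq D^b\MT(F)$.

The duality does not tell us what the coalgebra is. Moreover, the application to motives in \cite[Example 2.20]{Pri} rests on a vanishing theorem of Ayoub for the category of all motives, which does not pass to the Tate subcategory. Goncharov conjectured in \cite{Go1,Go2} that $L(F)$ is spanned by multiple polylogarithms, subject only to relations defined by induction on the weight. Charlton, Matveiakin, Radchenko and Rudenko \cite{CMRR} made this precise by constructing a Lie coalgebra $\Lf(F)$, which they conjecture to be $L(F)$. Kupers, Rudenko and Sierra \cite{KRS2} have since given a presentation of $L(F)$ for number fields, using the cohomology of arithmetic groups. For general fields, the resulting description of $K$-theory is known in weight $2$ \cite{Su1}, in part in weight $3$ \cite{KRS1}, and in and next to the Milnor range \cite{Bol}.

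Our main result, Theorem \ref{main}, treats all weights over any algebraically closed field $F$. The space $L_n(F)$ is spanned by the correlators $\Cor(x_0,\dots,x_n)$ with $x_i\in F$. Apart from their elementary symmetries, every relation between correlators is a sum of relations
\[
\sum_{p\in C}\mathrm{ord}_p(g)\,\alpha(p)=0,
\]
where $g$ is a rational function on a curve $C$, and $\alpha$ is a family of correlators on $C$ whose cobracket vanishes by the relations of lower weight. These statements are unconditional. If BS holds, then all these relations are valid, and we obtain an explicit complex computing $K_*(\mathbb{C})_\Q$ (Corollary \ref{Ktheory}). In positive characteristic, BS implies that $\Lf(F)\cong L(F)$ for every infinite field $F$.

Section \ref{gensn} deals with generators. We show that the correlators form a cofree Lie coalgebra modulo weight $1$ (Proposition \ref{cofree}), and combine this with the rank filtration to see that they span $L(F)$ and that $\H^{>0}\bL(F)=0$ (Theorem \ref{span}). Section \ref{relsn} deals with relations. The missing relations would form a functor invariant under purely transcendental extensions, and rationality of $\GL_a$ shows that $\bL$ admits no non-zero derived maps to such a functor (Proposition \ref{acyclic}). In Section \ref{kpisn}, we prove the $K(\pi,1)$ conjecture for $\Q(t)$, show that $\H^{>0}\bL(\mathbb{R})=0$, and reduce the vanishing of $\H^{>0}\bL$ for all fields to Goncharov's conjecture that correlators span.

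We do not prove BS, nor the $K(\pi,1)$ conjecture for all fields. In characteristic $0$, our relations use all curves, and we do not show that $\mathbb{P}^1$ suffices as predicted in \cite{CMRR}.

\subsection*{Notational conventions}

All coefficients are rational, and we write $K^\times$ for $K^\times\ten\Q$ when regarding it as a vector space. Tensor products of dg objects are derived. Subscripts denote weights, and a complex is \emph{connective} if $\H^{>0}=0$. Fix a prime field $k$; all fields contain $k$. By BS we mean that $\H^i(K,\Q(w))=0$ for $i\le 0<w$ and all such fields $K$.

We treat two classes $\cK$ of fields together:
\begin{enumerate}
\item[(I)] $\cK$ is the class of algebraically closed fields, and $K^+:=\bar K$;
\item[(II)] $k=\mathbb{F}_p$, BS is assumed, $\cK$ is the class of infinite fields, and $K^+:=K$.
\end{enumerate}

\tableofcontents

\section{Background}

\subsection{The Lie coalgebra of Tate motives}

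\begin{definition}
For a weight-graded commutative dg algebra $A=\Q\oplus A_1\oplus A_2\oplus\cdots$, let $\bL(A)[-1]$ be its complex of derived indecomposables. For a connected regular scheme or smooth stack $X$ over $k$, set
\[
\cN(X):=\bigoplus_{w\ge0}\mathbf{R}\Gamma(X,\Q(w)),\qquad \bL(X):=\bL(\cN(X)),\qquad L(X):=\H^0\bL(X).
\]
\end{definition}

The algebra $A$ has a minimal model $\Sym(\H^*\bL(A)[-1])$. The quadratic part of the differential makes $\H^*\bL(A)$ a Lie coalgebra, with $\H^0\bL(A)$ as a quotient. We write $\delta$ for the cobracket, call its kernel the \emph{primitive} elements, and write $\H^*(M)$ for the Chevalley--Eilenberg cohomology of a Lie coalgebra $M$.

The complex $\bL_n(A)$ is a finite extension of summands of tensor products of the $A_w[1]$, $w>0$. The functor $\bL$ preserves filtered colimits, and a morphism $A\to B$ gives a cofibre sequence $\bL(A)\to\bL(B)\to\bL(B\ten_A\Q)$. When $\bL(F)$ is concentrated in degree $0$, Koszul duality identifies $\DMT(F)$ with the bounded derived category of finite-dimensional graded $L(F)$-comodules, and $\H^i(F,\Q(n))$ with $\H^i(L(F))_n$; see \cite{BK,Lev} and \cite[\S 2.2]{Pri}.

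Take a discrete valuation $v$ on $K$, trivial on $k$, with uniformiser $\pi$ and residue field $\kappa$. By purity, $i^*j_*\Q$ is the free algebra on the class of $\pi$. Sending this class to $0$ gives a morphism $s_v\colon\cN(K)\to\cN(\kappa)$, extending restriction from the valuation ring.

\begin{lemma}\label{lines}
For $F\in\cK$, the maps $L(F)\to L(F(t))\to L(F(t)^+)$ are injective, and every primitive element of $L_n(F(t))$ with $n\ge2$ lies in $L_n(F)$.
\end{lemma}
\begin{proof}
The first map is split by specialisation. In case (II), BS identifies the primitive elements with $\H^1(-,\Q(n))$, and localisation gives $\H^1(F(t),\Q(n))=\H^1(F,\Q(n))$.

In case (I), localisation gives $\cN(F(t))\ten_{\cN(F)}\Q\simeq\Q\oplus V[-1]$, for $V=F(t)^\times/F^\times$ in weight $1$. Thus $L(F(t))/L(F)$ is the cofree Lie coalgebra on $V$, which has no primitive elements of weight $\ge2$. An element of least weight in the kernel of $L(F(t))\to L(\overline{F(t)})$ is primitive, so it has weight $1$ or lies in $L(F)$. It is then zero, because $\overline{F(t)}$ is a filtered union of smooth $F$-algebras, each of which has an $F$-point.
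\end{proof}

\subsection{Correlators}

We recall the constructions of \cite[\S2]{CMRR}.

\begin{definition}
Let $\cA_n(K)$ be spanned by symbols $[x]=[x_0,\dots,x_n]$ with $x_i\in K$. These are invariant under cyclic permutation and translation, and also under scaling if $n\ge2$. We impose $[0,\dots,0]=[1,0,\dots,0]=0$ and $[0,xy]=[0,x]+[0,y]$ for $x,y\ne0$, so $\cA_1(K)=K^\times$. With indices taken modulo $n+1$, the cobracket is
\begin{equation}\label{cobracket}
\delta[x_0,\dots,x_n]=\sum_{a=0}^n\sum_{i=1}^{n-1}[x_a,x_{a+1},\dots,x_{a+i}]\wedge[x_a,x_{a+i+1},\dots,x_{a+n}].
\end{equation}
For a discrete valuation $v$, define $\Sp_v[x]$ by translating and scaling by a power of $\pi$ until the entries are integral and not all congruent, and then reducing. This commutes with $\delta$, and is independent of $\pi$ for $n\geq 2$.

For $K$ infinite, define $\Lf(K)=\cA(K)/\cR(K)$ inductively. Here $\cR_1=0$, and $\cR_n(K)$ is spanned by the elements $\Sp_{t\to0}\alpha-\Sp_{t\to1}\alpha$, for $\alpha\in\cA_n(K(t))$ with $\delta\alpha=0$ in $\Lambda^2\Lf(K(t))$.
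\end{definition}

By \cite[\S2.3]{CMRR}, the maps $\Sp_{t\to a}$ descend to $\Lf(K(t))$, and the primitive elements of $\Lf_n(K(t))$ lie in $\Lf_n(K)$ for $n\ge2$.

\begin{proposition}\label{realise}
There is a natural morphism $r\colon\cA(K)\to L(K)$ of Lie coalgebras, $[x]\mapsto\Cor(x)$, which is the identity in weight $1$ and satisfies $r\Sp_v=s_vr$. The elements $\Cor(x)$ satisfy the shuffle relations, and are defined over any base on which the non-zero differences $x_i-x_j$ are units.
\end{proposition}
\begin{proof}
The space $X_m$ of $m$ distinct points of $\mathbb{A}^1_k$ is an iterated fibration in punctured lines. It thus carries an abelian category of mixed Tate motives, containing the fundamental groupoid of the universal punctured line \cite{DG,Lev}. Goncharov's construction (\cite[\S10]{Go3}, \cite[\S2]{GR}) gives correlators in $L(X_m)$ with the stated symmetries, shuffle relations and cobracket. A tuple with $m$ distinct entries gives a point of $X_m$, along which we pull back.

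For $n\ge2$, the correlators descend to $\mathcal{M}_{0,m+1}$. A valuation centres our point on a stratum of $\overline{\mathcal{M}}_{0,m+1}$, and $s_v$ factors through specialisation to the torus bundle $T$ of normal directions along that stratum. So it suffices to compare the two specialisations in $L_n(T)$. By induction on $n$, their difference is primitive. Since $T$ is again an iterated fibration in punctured lines, the difference lies in $\H^1(k,\Q(n))$. This group is zero for $k$ finite. For $k=\Q$ it is detected by the Hodge realisation, where the comparison is known (\cite[Theorem 11]{Mal}, \cite{CMRR}).
\end{proof}

\begin{definition}
Write $M(K)\subset L(K)$ for the image of $r$.
\end{definition}

\begin{lemma}\label{factor}
For $F\in\cK$, the map $r$ factors through $\Lf(F)$, and we have $M(F(t)^+)\cap L(F)=M(F)$.
\end{lemma}
\begin{proof}
We show by induction on $n$ that $\cR_n(K)$ vanishes in $L(K^+)$ for all infinite $K$. If $\alpha\in\cA_n(K(t))$ is primitive in $\Lf(K(t))$, then $r\alpha\in L(K^+(t))$ is primitive by induction and Lemma \ref{lines}. It is therefore constant, so its specialisations agree. For the second statement, an expression in terms of correlators spreads out over a smooth curve with an $F$-point, and we restrict to that point.
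\end{proof}

Let $\mathrm{Sh}$ be the quasi-shuffle Hopf algebra of words in letters $(u,m)\in K^\times\times\mathbb{Z}_{>0}$. Its coproduct is deconcatenation, and in its product the letters $(u,m)$ and $(u',m')$ merge to $(uu',m+m')$. Write $0^j$ for a string of $j$ zeros, and $I(a;y;b):=[y,b]-[a,y]$. For $w=(u_1,m_1)\cdots(u_s,m_s)$, set
\[
\Li_j(w):=(-1)^sI(0;0^j,1,0^{m_1-1},u_1,0^{m_2-1},u_1u_2,\dots,0^{m_s-1};u_1\cdots u_s).
\]

\begin{lemma}\label{identities}
The following hold in $\Lf(K)$, for $n\ge2$ and any $x\in K^{n+1}$ having both zero and non-zero entries.
\begin{enumerate}
\item If $q\ne\mathrm{char}\,k$ is a prime with $\mu_q\subset K$, then $\sum_{\zeta\in\mu_q^{n+1}}[\zeta_0x_0,\dots,\zeta_nx_n]=q[x_0^q,\dots,x_n^q]$.
\item If $k=\mathbb{F}_p$, then $[x_0^p,\dots,x_n^p]=p^n[x]$.
\item For $j\ge1$, the map $\Li_j$ kills quasi-shuffle products of non-empty words.
\end{enumerate}
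\end{lemma}
\begin{proof}
First take the $x_i$ and $u_i$ to be independent variables. The formulae in (1) and (2) then hold in weight $1$. By \eqref{cobracket} and induction, the difference of the two sides is primitive, hence constant. It vanishes on specialising to $(1,0,\dots,0)$.

For $j=0$, (3) is \cite[Proposition 34]{CMRR}. The shuffle relations for $I$ give $\Li_j=\Li_0\circ\partial^j/j!$, where $\partial$ is the derivation for concatenation given by $\partial(u,m)=-m(u,m+1)$. Since $\partial$ is also a derivation for the quasi-shuffle product, (3) follows for all $j$ (compare \cite[Proposition 3.10]{Rud}).

Now specialise the variables. Every symbol involved retains a zero and a non-zero entry, so $\Sp$ is just substitution.
\end{proof}

\subsection{Homology of general linear groups}

For an infinite field $K$, let $E_{a,d}(K)$ be the $d$th homology group in rank $a$ of the derived indecomposables of $\bigoplus_{a>0}\Q[B\GL_a(K)]$, with product given by block sum. Set $\cG_n(K):=E_{n,2n-1}(K)$. For an edge $e=(i,j)$ and a tuple $x$, write $x_e:=x_i-x_j$.

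\begin{theorem}[\cite{GKRW}, {\cite[Theorem C]{KRS1}}]\label{KRS}
We have $E_{a,d}(K)=0$ for $d\le2a-2$, unless $(a,d)=(1,0)$. The Lie coalgebra $\cG(K)$ is spanned by elements $\Cor^\cG(x)$, for non-constant tuples $x$, and $\cG_1(K)=K^\times$. These elements are translation invariant and satisfy the shuffle relations. Their cobracket is given by \eqref{cobracket} when the $x_i$ are distinct. They also satisfy
\begin{equation}\label{decomp}
\Cor^\cG(x)-\Cor^\cG(y)=\sum\pm\Cor^\cG(0,x_{e_1}/y_{e_1},\dots,x_{e_n}/y_{e_n}),
\end{equation}
where $(e_1,\dots,e_n)$ runs over a fixed finite set of spanning trees on $\{0,\dots,n\}$, and terms in which some $y_{e_i}$ vanishes are omitted.
\end{theorem}

For a number field $K$, Borel's calculations show that $\bL(K)$ is concentrated in degree $0$, and \cite[Corollary B]{KRS2} says that $L(K)=M(K)$.

\section{Generators}\label{gensn}

\subsection{Cofreeness}

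We will use the Shirshov--Witt theorem in the following form. If a Lie coalgebra $M$, graded in positive degrees, has $\H^{\ge2}(M)=0$, then so does each graded quotient of $M$. Indeed, the quotient corresponds to a closed subgroup of a pro-unipotent group of cohomological dimension $\le1$, and Shapiro's lemma applies. In particular, this covers quotients of the indecomposables of $\mathrm{Sh}$, since $\mathrm{Sh}$ is cofree as a coalgebra.

The use of roots to separate weights in the next proof comes from \cite{CGRR}; see also \cite{CRR}.

\begin{proposition}\label{cofree}
For $F\in\cK$, the Lie coalgebra $\bar M:=M(F)/M_1(F)$ satisfies $\H^{\ge2}(\bar M)=0$.
\end{proposition}
\begin{proof}
Let $D_d\subset\bar M$ be spanned by the elements $\Cor(0^j,x_0,\dots,x_{d'})$ with $j\ge1$, $d'\le d$ and $x_i\in F$. Then $D_0=0$. By translating one entry to $0$, we see that
\begin{equation}\label{drop}
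\bar M_m\subset D_{m-1}.
\end{equation}

Each term of \eqref{cobracket} for $\Cor(0^j,x_0,\dots,x_d)$ is a wedge of two pieces sharing one entry. If the shared entry is one of the $j$ zeros, then either one piece consists of zeros, or the pieces lie in $D_i$ and $D_{d-1-i}$ for some $i$. If one piece is a string of consecutive $x$'s, of weight $m$, then the pieces lie in $D_{m-1}$ and $D_{d-m}$, by \eqref{drop}. The remaining terms are
\[
\Cor(0^{j_2},x_i,\dots,x_d)\wedge\Cor(0^{j_1},x_0,\dots,x_i),\qquad j_1+j_2=j,\quad j_1,j_2\ge1.
\]
So $D$ is a filtration of Lie coalgebras, and only these last terms survive in $\gr^D\bar M$.

If $x_0$ or $x_d$ is zero, it joins the block of zeros and the correlator lies in $D_{d-1}$. After scaling, $\gr^D_d\bar M$ is therefore spanned by the classes
\[
W_j(w):=(-1)^s\Cor(0^j,1,0^{m_1-1},u_1,\dots,0^{m_s-1},u_1\cdots u_s),\qquad j\ge1,
\]
for words $w$ of degree $\sum m_i=d$. For the same reason, the terms above with $x_i=0$ vanish, giving
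\[
\delta W_j(w)=\sum_{w=w'w''}\ \sum_{j_1+j_2=j}W_{j_2}(w'')\wedge W_{j_1}(w').
\]
Moreover $W_j(w)$ is the class of $\Li_j(w)$, since the other correlator in $\Li_j(w)$ lies in $D_{d-1}$. By Lemma \ref{identities}(3), $W_j$ kills products.

Fix $N$. The space $\gr^D\bar M$ is bigraded by $d$ and by $j$ (the weight minus $d$), and the components with $j>Nd$ form a coideal. Let $M'$ be the quotient. Up to the sign of the cobracket,
\[
w\longmapsto\sum_{1\le j\le Nd}W_j(w)
\]
is a morphism of Lie coalgebras from the indecomposables of $\mathrm{Sh}$ to $M'$, graded by $d$.

We claim that it is surjective. In case (I), choose a prime $q\ne\mathrm{char}\,k$, and replace $(x_0,\dots,x_d)$ by the sum of the tuples $(\zeta_ix_i^{1/q})_i$ over $\zeta\in\mu_q^{d+1}$. By Lemma \ref{identities}(1), this multiplies $W_j$ by $q^{1-j}$. In case (II), replace each $x_i$ by $x_i^p$, which multiplies $W_j$ by $p^{d+j}$. Either way, the image in degree $d$ is stable under an operator having distinct eigenvalues on the finitely many components. It surjects onto each component, so it is everything.

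Thus $\H^{\ge2}(M')=0$. In weights $\le N$ we have $M'=\gr^D\bar M$, and $N$ was arbitrary, so $\H^{\ge2}(\gr^D\bar M)=0$. The filtration is finite in each weight, and the result follows.
\end{proof}

\subsection{Euler classes}

Since the orientation of motivic cohomology is coherently multiplicative, top Chern classes define a natural morphism of graded $E_\infty$-algebras
\[
\bigoplus_{a>0}\Q[B\GL_a]\longrightarrow\bigoplus_{a>0}\cN_a[2a].
\]
On indecomposables it kills $E_{1,0}$, so it induces a morphism $\eu\colon\cG(K)\to L(K)$ of Lie coalgebras.

\begin{proposition}\label{euler}
For $F\in\cK$, we have $\eu(\cG(F))\subset M(F)$. Moreover, \eqref{decomp} holds for $\Cor$ in $L(F)$ whenever $x$ is non-constant and the $y_i$ are algebraically independent over $k$.
\end{proposition}
\begin{proof}
Call a tuple \emph{generic} if its entries are algebraically independent over $k$. By Lemma \ref{lines}, we may work in a large field obtained from $F$ by repeating the operation $F\mapsto F(t)^+$.

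We first show that $\eu\,\Cor^\cG(y)=\pm\Cor(y)$ for generic $y$, with a sign depending only on $n$. This is clear for $n=1$. For $n\ge2$, the difference $c(y)$ is primitive by induction. Lemma \ref{lines} shows that it is defined over $k(y_j:j\ne i)^+$ for each $i$, so it does not change when $y_i$ is replaced by another variable. Thus $c(y)$ is the same for all generic $y$. The shuffle relation of type $(1,n-1)$ gives $n\,c(y)=0$.

For a non-constant $x\in F^{n+1}$ and independent variables $\eta_i$ over $F$, apply \eqref{decomp} to the pair $(\eta,x)$. The ratios $\eta_e/x_e$ along a tree are algebraically independent, so this expresses $\Cor^\cG(x)$ in terms of translates of generic tuples. Hence $\eu\,\Cor^\cG(x)\in M(F)$, by Lemma \ref{factor}.

Finally, when all the $x_i$ and $y_i$ are independent, applying $\eu$ gives \eqref{decomp} for $\Cor$. We then specialise the $x_i$ one at a time. If the resulting tuple $x$ is non-constant, then every spanning tree has an edge with $x_e\ne0$, so $\Sp$ is substitution.
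\end{proof}

\subsection{The rank filtration}

\begin{lemma}\label{criterion}
Suppose that $\bL(A)$ is connective in weights $<n$. Let $I\subset\H^0\bL(A)$ be a Lie subcoalgebra, equal to $\H^0\bL(A)$ in weights $<n$, with $\H^{\ge2}(I)=0$. Then the projection to indecomposables
\[
\H^{\ge1}(A_n)\longrightarrow\H^{\ge0}\bL_n(A)/I_n
\]
is surjective.
\end{lemma}
\begin{proof}
In the minimal model, let $A'$ be the dg subalgebra generated by $I_{\le n}$ and $\H^{<0}\bL_{\le n}(A)$. Then $A_n/A'_n$ is the target shifted by $[-1]$, so it suffices to show that $\H^{\ge2}(A'_n)=0$.

Give the generators from $I$ filtration $0$, and those from $\H^{-j}$ filtration $j+1$. For reasons of degree, the differential does not lower this filtration. The part which preserves it is the Chevalley--Eilenberg differential of $I$, with coefficients in $\Sym(\H^{<0}\bL(A)[-1])$. These coefficients lie in degrees $\le0$, and filtering by weight makes them trivial. The vanishing now follows from $\H^{\ge2}(I)=0$.
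\end{proof}

\begin{theorem}\label{span}
For $F\in\cK$, the complex $\bL(F)$ is connective and $L(F)=M(F)$.
\end{theorem}
\begin{proof}
We use induction on the weight $n$, the case $n=1$ being clear. Set $A:=\cN(F)\ten_{\Sym\,\cN_1(F)}\Q$, so that $\bL(A)=\bL(F)/\bL_1(F)$. By Proposition \ref{cofree} and Lemma \ref{criterion}, the map
\begin{equation}\label{onto}
\H^{\ge1}(A_n)\longrightarrow\H^{\ge0}\bL_n(F)/M_n(F)
\end{equation}
is surjective. We will show that it is zero.

Consider presheaves of complexes on the $(2,1)$-category whose objects are spectra of fields and the $k$-stacks $B_{\mathbf a}=\prod_iB\GL_{a_i}$. Call a presheaf \emph{small} if it is a colimit of shifts of the $\Q[B_{\mathbf a}]$ with all $a_i<n$. Set
\[
Y:=\mathrm{cone}(\bL_n(k)\to\bL_n)[2n-1].
\]
The algebra $\cN(B_{\mathbf a})$ is free over $\cN(k)$ on the Chern classes. Hence $Y(B_{\mathbf a})\simeq0$ if all $a_i<n$, while $Y(B\GL_n)\simeq\Q c_n$. By Yoneda's lemma, $\RHom(Z,Y)\simeq0$ for all small $Z$.

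Let $\bK$ be the rationalised group completion of the groupoid of vector bundles. This is a presheaf of algebras over $\Lambda:=\Q[B\mathbb{G}_m]$. The Chern character $\bK\to\prod_w\cN_w[2w]$ is a morphism of $E_\infty$-algebras, and an equivalence on fields \cite[\S14.2]{CD}. Projecting to indecomposables gives a morphism $\bK\to\Q\oplus Y$ to the trivial square-zero extension. Its restriction to $\Lambda$ is trivial, because the indecomposables of $\Lambda$ are small. We thus obtain
\[
\theta\colon\bK\ten_\Lambda\Q\longrightarrow Y.
\]
As $\Lambda(F)$ is free on $F^\times[1]$, we have $(\bK\ten_\Lambda\Q)(F)\simeq\bigoplus_wA_w[2w]$. The indecomposables of $A$ are a summand of those of $\cN(F)$, so on $A_n[2n]$ the map $\theta$ is the projection to indecomposables. Now $\bL_n(k)$ is either zero or is concentrated in degree $0$ and spanned by correlators. Therefore \eqref{onto} factors through $\theta$.

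Filtering the iterated bar constructions which define $\bK$ by total rank gives Rognes's filtration $\mathrm{Fil}_a\bK$ (\cite{Rog}, \cite{KRS1}). It is a filtration by $\Lambda$-modules. The presheaf $\mathrm{Fil}_a\bK$ is a colimit of shifts of the $\Q[B_{\mathbf a}]$ with $\sum a_i\le a$, and $\gr_a\bK(F)$ has homology $E_{a,*}(F)$. Thus $\mathrm{Fil}_{n-1}\bK\ten_\Lambda\Q$ is small, and $\theta$ factors through $(\bK/\mathrm{Fil}_{n-1}\bK)\ten_\Lambda\Q$.

By Theorem \ref{KRS}, the value of this presheaf at $F$ has no homology below degree $2n-1$, and its homology in that degree is a quotient of $\cG_n(F)$. So \eqref{onto} vanishes on $\H^{\ge2}(A_n)$, and the image of $\H^1(A_n)$ lies in that of $\cG_n(F)$.

Finally, $\gr_n\bK$ is an extension of a small presheaf by $\Q[B\GL_n]$, so $\RHom(\gr_n\bK,Y)\simeq\Q c_n$. This is generated by the Euler class, so $\theta$ is a multiple of $\eu$ on $\cG_n(F)$. Its image lies in $M_n(F)$, by Proposition \ref{euler}.
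\end{proof}

\section{Relations}\label{relsn}

\subsection{Rational equivalence}

\begin{definition}\label{Sdef}
For algebraically closed fields $F$, define $\cB(F)=\cA(F)/\cS(F)$ by induction on the weight. Set $\cS_1=0$. For $n\ge2$, let $\cS_n(F)$ be spanned by the elements
\[
\alpha(\mathrm{div}\,g):=\sum_{p\in C(F)}\mathrm{ord}_p(g)\,\Sp_p\alpha,
\]
where $C$ is a smooth projective connected curve over $F$, $g\in F(C)^\times$, and $\alpha\in\cA_n(F(C))$ satisfies $\delta\alpha=0$ in $\Lambda^2\cB(\overline{F(C)})$.
\end{definition}

\begin{remark}
This follows the definition of higher Bloch groups in \cite{Go1}, but with principal divisors in place of all divisors of degree $0$. The larger set of relations would force $\H^1(-,\Q(n))$ to be constant along all curves, which is Beilinson's rigidity conjecture. Definition \ref{Sdef} avoids this.
\end{remark}

\begin{lemma}\label{inject}
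For an extension $F\subset F'$ of algebraically closed fields, the map $\cB(F)\to\cB(F')$ is injective.
\end{lemma}
\begin{proof}
Unwinding the induction, membership of $\cS_n(F')$ is witnessed by finitely many curves, functions and identities between symbols, over finite extensions of a tower of function fields. These spread out over an integral $F$-variety $Z$. After shrinking $Z$, the curves form smooth families, the points involved are sections, and all orders of vanishing and coincidences of entries are constant in the fibres. The fibre over an $F$-point of $Z$ is then a witness over $F$.
\end{proof}

\subsection{Birational functors}

Fix a field $F$, and let $\cE$ be the category of its finitely generated extensions.

\begin{definition}
Say that a functor $P$ from $\cE$ to vector spaces is \emph{birational} if $P(K)\to P(K(t))$ is an isomorphism for all $K$.
\end{definition}

The following is similar in spirit to Suslin's rational contractibility \cite{Su2}.

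\begin{proposition}\label{acyclic}
If $P$ is birational, then $\RHom(\bL_n,P)\simeq0$ for all $n\ge1$, in the derived category of functors on $\cE$.
\end{proposition}
\begin{proof}
Let $G$ be a product of general linear groups over $F$. The functor $K\mapsto\Q[G^j(K)]$ is the sum of the projective functors represented by the residue fields $F(x)$ of the points $x$ of the scheme $G^j$. So $\RHom(\Q[BG],P)$ is the complex of inhomogeneous cochains, with $j$th term $\prod_{x\in G^j}P(F(x))$.

Write $(\gamma,x)$ for the generic point of $G\times x$. Its residue field is purely transcendental over $F(x)$, so we can define an operator $h$ by
\[
(hc)(x):=c(\gamma,x)\in P(F(\gamma,x))=P(F(x)).
\]
For $x=(g_1,\dots,g_j)$, the element $\gamma g_1$ is again generic over $F(x)$. It follows that $dh+hd=\mathrm{id}$ in positive degrees. Hence $\Q[BG]\to\Q$ induces an equivalence on $\RHom(-,P)$.

Each tensor power $\bK^{\ten s}$ is a colimit of shifts of such functors $\Q[BG]$. Replacing each $BG$ by a point in this colimit gives the rank map $\bK^{\ten s}\to\Q$, which therefore also induces an equivalence on $\RHom(-,P)$. For $w_1,\dots,w_s>0$, the Chern character makes a shift of $\cN_{w_1}\ten\cdots\ten\cN_{w_s}$ a summand of the fibre of the rank map. As $\bL_n$ is a finite extension of summands of shifts of these, the result follows.
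\end{proof}

\subsection{The presentation}

\begin{theorem}\label{main}
\begin{enumerate}
\item If $F$ is algebraically closed, then $r\colon\cA(F)\to L(F)$ is surjective and $\ker r\subset\cS(F)$. If BS holds, then $\ker r=\cS(F)$, so $\cB(F)\cong L(F)$.
\item If BS holds in characteristic $p>0$, then $r\colon\Lf(F)\to L(F)$ is an isomorphism for every infinite field $F$ of characteristic $p$.
\end{enumerate}
\end{theorem}
\begin{proof}
Surjectivity is Theorem \ref{span}. By a \emph{relation} we will mean an element of $\cS$ in case (I), and of $\cR$ in case (II). We show by induction on $n$, for all $F\in\cK$, that every element of $J(F):=\ker(\cA_n(F)\to L_n(F))$ is a relation. This is clear for $n=1$, so let $n\ge2$. By induction, the cobracket of an element of $J$ vanishes modulo relations. In particular:
\begin{itemize}
\item[$(*)$] if $\alpha\in\cA_n(K(\eps))$ maps to $J(K(\eps)^+)$, then $\Sp_{\eps\to0}\alpha-\Sp_{\eps\to1}\alpha$ is a relation over $K^+$.
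\end{itemize}

Fix $F\in\cK$. For a functor $X$ on $\cK$, define a functor on $\cE$ by
\[
X^\natural(K):=X(K^+)^{\mathrm{Aut}(K^+/K)}.
\]
The actions involved are discrete and the coefficients rational, so $X\mapsto X^\natural$ is exact. Let $\bar J$ be the image of $J$ modulo relations, and set $P:=\bar J^\natural$. We must show that $J(F)\to P(F)$ is zero.

\emph{Step 1: $P$ is birational.} In case (II), $P(K)$ is the kernel of $\Lf_n(K)\to L_n(K)$. It consists of primitive elements, and those over $K(t)$ are constant, so the claim follows from Lemma \ref{lines}.

In case (I), $P(K)\to P(K(t))$ is injective by Lemma \ref{inject}. Take $\xi\in P(K(t))$, and lift it to a Galois-invariant element of $J(\overline{K(t)})$. This comes from some $\alpha\in\cA_n(\bar K(C))$, for a finite cover $t\colon C\to\mathbb{P}^1_{\bar K}$ of degree $d$. Enlarging $C$, we may assume that $r\alpha=0$ in $L(\bar K(C))$.

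Extend scalars to $\overline{K(s)}$, and take $g=(t-s)/t$. The zeros of $g$ correspond to the embeddings $\bar K(C)\to\overline{K(s)}$ over $\bar K$ sending $t$ to $s$. By Galois invariance, $\alpha$ specialises to $\xi(s)$ at each of them. The relation $\alpha(\mathrm{div}\,g)$ thus reads
\[
d\cdot\xi(s)=\sum_{t(p)=0}\mathrm{ord}_p(t)\,\Sp_p\alpha.
\]
The right-hand side lies in $J(\bar K)$, since $r$ commutes with specialisation. Its class is Galois-invariant by Lemma \ref{inject}, so $\xi\in P(K)$.

\emph{Step 2: $J^\natural\to P$ extends to a natural transformation $\rho\colon\cA_n^\natural\to P$.} Extending functors on $\cE$ to $\cK$ by filtered colimits, $\natural$ becomes an exact localisation of the category of functors on $\cE$, with exact right adjoint, and $P$ is local. Proposition \ref{acyclic} therefore gives
\[
\RHom(\bL_n^\natural,P)\simeq\RHom(\bL_n,P)\simeq0.
\]
By Theorem \ref{span}, $\bL_n^\natural$ is connective, with $\H^0=L_n^\natural$. So $\mathrm{Ext}^1(L_n^\natural,P)$ embeds in $\mathrm{Hom}(\bL_n^\natural,P[1])=0$. The exact sequence
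\[
0\to J^\natural\to\cA_n^\natural\to L_n^\natural\to0
\]
now gives $\rho$. Note that $\rho$ kills every relation lying in $J$.

\emph{Step 3: $\rho$ vanishes on $\cA_n(F)$.} First let $y$ be a tuple having both zero and non-zero entries, the latter algebraically independent over $F$. Then $c:=\rho[y]$ lies in $P(F(y))=P(F)$. By naturality, it depends only on the positions of the zeros.

Let $\alpha(y)$ be the difference of the two sides in Lemma \ref{identities}(1) in case (I), or in Lemma \ref{identities}(2) in case (II). It lies in $J$. Multiplying all but one of the non-zero entries by $\eps$ and applying $(*)$ shows that it is a relation, since $[1,0,\dots,0]=0$. Applying $\rho$ gives $q^{n+1}c=qc$ or $c=p^nc$. Hence $c=0$.

Now take any non-constant $x\in F^{n+1}$, and independent variables $\eta_0,\dots,\eta_n$. Set $z=(1-\eps)x+\eps\eta$ and
\[
\beta:=[z]-[\eta]-\sum\pm[0,z_{e_1}/\eta_{e_1},\dots,z_{e_n}/\eta_{e_n}],
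\]
with the sum as in \eqref{decomp}. This lies in $J$, by Proposition \ref{euler}. At $\eps=1$ it vanishes, because $[0,1,\dots,1]=0$. By $(*)$, its value at $\eps=0$ is a relation, so in $P(F(\eta))=P(F)$ we have
\[
\rho[x]=\rho[\eta]+\sum\pm\rho[0,x_{e_1}/\eta_{e_1},\dots,x_{e_n}/\eta_{e_n}].
\]
After translating $\eta$ by $-\eta_0$, every tuple on the right is of the form just considered. Thus $\rho[x]=0$, so $J(F)\to P(F)$ is zero, completing the induction. With Lemma \ref{factor}, this proves (2).

\emph{Step 4: under BS, $\cS_n(F)\subset J(F)$.} Take $C$, $g$ and $\alpha$ as in Definition \ref{Sdef}. By induction on $n$, the element $r\alpha$ is primitive over $\overline{F(C)}$. Passing to a finite cover of $C$ multiplies $\alpha(\mathrm{div}\,g)$ by the degree, so we may assume that $r\alpha$ is primitive over $F(C)$. By BS and localisation, it then lies in $\H^1(F(C),\Q(n))=\H^1(C,\Q(n))$. Motivic cohomology is homotopy invariant and has transfers, so the value of this class on a principal divisor is zero.
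\end{proof}

\begin{corollary}\label{Ktheory}
Assume BS, and let $F$ be algebraically closed. Then $\DMT(F)$ is the bounded derived category of finite-dimensional graded $\cB(F)$-comodules. For $n\geq 1$, the Adams eigenspace $K^{(n)}_{2n-i}(F)_\Q$ is the $i$th cohomology group of
\[
\cB_n(F)\xrightarrow{\delta}(\Lambda^2\cB(F))_n\xrightarrow{\delta}\cdots\xrightarrow{\delta}\Lambda^nF^\times,
\]
placed in degrees $1,\dots,n$. The same holds with $\Lf(F)$ in place of $\cB(F)$ for every infinite field $F$ of positive characteristic.
\end{corollary}
\begin{proof}
By BS and Theorem \ref{span}, $\bL(F)$ is concentrated in degree $0$, and Theorem \ref{main} identifies it.
\end{proof}

\section{The $K(\pi,1)$ conjecture over other fields}\label{kpisn}

\subsection{Rational function fields}

We adapt the filtration by degree of \cite{Mil,BT}.

\begin{proposition}\label{milnor}
Suppose that for every finite extension $\kappa$ of $K$, the complex $\bL(\kappa)$ is connective and $L(\kappa)=M(\kappa)$ in weights $<n$. Then the cone of $\bL_n(K)\to\bL_n(K(t))$ is connective.
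\end{proposition}
\begin{proof}
Well-order the closed points of $\mathbb{A}^1_K$ by increasing degree, and let $U_x$ be the complement of the points preceding $x$. We show by transfinite induction that the cone of $\bL(K)\to\bL(U_x)$ is connective in weights $\le n$. Homotopy invariance starts the induction, and limit steps are filtered colimits.

Set $U=U_x$ and $\kappa=\kappa(x)$. Any tuple in $\kappa$ lifts to a tuple of polynomials of degree $<\deg x$, whose non-zero differences are units on $U$. So in weights $<n$, the map $\bL(U)\to\bL(\kappa)$ of connective complexes is surjective on $\H^0$. Its cone then lies in degrees $\le-1$, so $T:=\cN(\kappa)\ten_{\cN(U)}\Q$ is connective in these weights.

By localisation, the augmentation ideal of $\cN(U\smallsetminus x)\ten_{\cN(U)}\Q$ is $T[-1]$, with weights raised by $1$. In weights $\le n$ it lies in degrees $\le1$, so $\bL$ of this algebra is connective in those weights. This is the cone of $\bL(U)\to\bL(U\smallsetminus x)$.
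\end{proof}

\begin{corollary}
For a number field $K$, the complex $\bL(K(t))$ is concentrated in degree $0$, so $\DMT(K(t))\simeq D^b\MT(K(t))$.
\end{corollary}
\begin{proof}
Proposition \ref{milnor} applies in all weights, by Borel's theorem and \cite[Corollary B]{KRS2}. Beilinson--Soul\'e vanishing for $K(t)$ follows from that for number fields by localisation.
\end{proof}

\begin{corollary}
If $L(K)=M(K)$ for all fields $K$ of characteristic $0$, then $\bL(F)$ is connective for all fields $F$ of characteristic $0$.
\end{corollary}
\begin{proof}
Use induction on the weight $n$. Since $\bL_n(K)\to\bL_n(K(t))$ is split, Proposition \ref{milnor} shows that $\H^i\bL_n$ is birational for $i>0$. For a field, $\cN_w$ lies in degrees $\le w$, so $\bL_n$ is bounded above on $\cE$. If its top cohomology were in degree $d>0$, the map $\bL_n\to(\H^d\bL_n)[-d]$ would be non-zero, contradicting Proposition \ref{acyclic}.
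\end{proof}

\subsection{Real closed fields}

\begin{proposition}
If $F$ is real closed, then $\bL(F)$ is connective.
\end{proposition}
\begin{proof}
Assume this in weights $<n$, and set $T:=\cN(\bar F)\ten_{\cN(F)}\Q$. Let $I$ be the image of $L(\bar F)$ in $\H^0\bL(T)$. As $\bL(\bar F)$ is connective, the cofibre sequence gives
\[
\H^{\ge0}\bL(T)/I\cong\H^{\ge1}\bL(F).
\]

Let $U$ be the complement of the rational points of $\mathbb{A}^1_F$. Evaluation at $\sqrt{-1}$ maps $L(U)$ onto $L(\bar F)$, by Theorem \ref{span} and the lifting argument of Proposition \ref{milnor}. So $I$ is a quotient of $L(U)/L(F)$, which is cofree as in Lemma \ref{lines}. Hence $\H^{\ge2}(I)=0$, and Lemma \ref{criterion} gives a Galois-equivariant surjection $\H^{\ge1}(T_n)\to\H^{\ge1}\bL_n(F)$. The Galois action on the target is trivial. The invariants of $T$ are $\cN(F)\ten_{\cN(F)}\Q=\Q$, so the source has no invariants, and the target is zero.
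\end{proof}

\begin{thebibliography}{GKRW}
\bibitem[BT]{BT} H. Bass and J. Tate, \emph{The Milnor ring of a global field}, in Lecture Notes in Math. 342, Springer, 1973.
\bibitem[BK]{BK} S. Bloch and I. Kriz, \emph{Mixed Tate motives}, Ann. of Math. 140 (1994).
\bibitem[Bol]{Bol} V. Bolbachan, \emph{On Goncharov's conjecture in next to Milnor degree}, preprint, 2024.
\bibitem[CGRR]{CGRR} S. Charlton, H. Gangl, D. Radchenko and D. Rudenko, \emph{On the Goncharov depth conjecture and polylogarithms of depth two}, Selecta Math. 30 (2024).
\bibitem[CMRR]{CMRR} S. Charlton, A. Matveiakin, D. Radchenko and D. Rudenko, \emph{The Hopf algebra of formal multiple polylogarithms}, arXiv:2411.15071.
\bibitem[CRR]{CRR} S. Charlton, D. Radchenko and D. Rudenko, \emph{Multiple polylogarithms and the Steinberg module}, preprint, 2025.
\bibitem[CD]{CD} D.-C. Cisinski and F. D\'eglise, \emph{Triangulated categories of mixed motives}, Springer, 2019.
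\bibitem[DG]{DG} P. Deligne and A. Goncharov, \emph{Groupes fondamentaux motiviques de Tate mixte}, Ann. Sci. \'Ec. Norm. Sup. 38 (2005).
\bibitem[GKRW]{GKRW} S. Galatius, A. Kupers and O. Randal-Williams, \emph{$E_\infty$-cells and general linear groups of infinite fields}, preprint, 2020.
\bibitem[Go1]{Go1} A. Goncharov, \emph{Geometry of configurations, polylogarithms, and motivic cohomology}, Adv. Math. 114 (1995).
\bibitem[Go2]{Go2} A. Goncharov, \emph{Polylogarithms in arithmetic and geometry}, Proc. ICM Z\"urich, 1994.
\bibitem[Go3]{Go3} A. Goncharov, \emph{Hodge correlators}, arXiv:0803.0297.
\bibitem[GR]{GR} A. Goncharov and D. Rudenko, \emph{Motivic correlators, cluster varieties and Zagier's conjecture on $\zeta_F(4)$}, arXiv:1803.08585.
\bibitem[KRS1]{KRS1} A. Kupers, D. Rudenko and I. Sierra, \emph{The Goncharov Lie coalgebra of a field}, arXiv:2606.23863.
\bibitem[KRS2]{KRS2} A. Kupers, D. Rudenko and I. Sierra, \emph{Mixed Tate motives over number fields}, arXiv:2608.26392.
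\bibitem[Lev]{Lev} M. Levine, \emph{Tate motives and the fundamental group}, in Cycles, motives and Shimura varieties, Tata Institute, 2010.
\bibitem[Mal]{Mal} N. Malkin, \emph{Shuffle relations for Hodge and motivic correlators}, preprint, 2020.
\bibitem[Mil]{Mil} J. Milnor, \emph{Algebraic $K$-theory and quadratic forms}, Invent. Math. 9 (1970).
\bibitem[Pri]{Pri} J. P. Pridham, \emph{Tannaka duality for enhanced triangulated categories II: $t$-structures and homotopy types}, preprint, 2013.
\bibitem[Rog]{Rog} J. Rognes, \emph{A spectrum level rank filtration in algebraic $K$-theory}, Topology 31 (1992).
\bibitem[Rud]{Rud} D. Rudenko, \emph{On the Goncharov depth conjecture and a formula for volumes of orthoschemes}, J. Amer. Math. Soc. 36 (2023).
\bibitem[Su1]{Su1} A. Suslin, \emph{$K_3$ of a field, and the Bloch group}, Trudy Mat. Inst. Steklov 183 (1990).
\bibitem[Su2]{Su2} A. Suslin, \emph{On the Grayson spectral sequence}, Trudy Mat. Inst. Steklov 241 (2003).
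\end{thebibliography}

\end{document}
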